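\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\rot}{rot}
\newcommand{\std}{\mathrm{std}}
\newcommand{\E}{\mathcal{E}}

\begin{document}
\title{JSJ decompositions of symplectic fillings without mixed tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the JSJ decomposition for symplectic fillings to stabilizations of a single sign. Let $L$ be a Legendrian knot in any closed contact 3-manifold, and let $W$ be a weak filling of the Legendrian surgery on an $m$-fold stabilization of $L$. We show that if $m>5b_2^+(W)+c$, where $c$ depends only on $L$ and its ambient manifold, then up to deformation $W$ is obtained by attaching the surgery handle to a filling of the ambient manifold. Stein examples show that a linear dependence on $b_2^+(W)$ is necessary. A single stabilization suffices if the cocore exists smoothly. Consequently a Stein handlebody with stabilized attaching circles carries just one symplectic structure filling its boundary, up to deformation and diffeomorphism. We also split fillings along universally tight tori, classify the fillings of large surgeries on many knots in $S^3$, and obtain a topological obstruction to smoothing surface singularities.
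\end{abstract}
\maketitle

\section{Introduction and statement of results}\label{sec:intro}

A Legendrian surgery description of a contact 3-manifold suggests a way to build its symplectic fillings, and one would like to know when there are no others. Write $M(L)$ for the result of Legendrian surgery along a link $L$ in a closed, connected, cooriented contact 3-manifold $(M,\xi)$. We say that a weak filling of $M(L)$ \emph{splits along} a sublink $L_I\subset L$ if it is deformation equivalent to the result of attaching Weinstein 2-handles along $L_I$ to a weak filling of $M(L\setminus L_I)$. Deformations are through weak fillings, and boundaries are identified tautologically away from the surgery knots. The JSJ decomposition of Christian and Menke gives the following sufficient condition.

\begin{theorem}[\cite{CM}]\label{thm:menke}
If $L\subset(M,\xi)$ is a Legendrian knot, then every weak filling of $M(S_+S_-(L))$ splits along $S_+S_-(L)$.
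\end{theorem}

The two opposite stabilizations produce a \emph{mixed torus}, and the filling is cut open along a solid torus which it bounds. Christian--Li \cite{CL} and Etnyre--Roy \cite{ER} used mixed tori to finish the classification of fillings of lens spaces, and \cite{CL} applies them to cables, Seifert fibered spaces and circle bundles. A mixed torus has a virtually overtwisted neighborhood, so this method stops once the contact structure is universally tight.

There is a reason for this. The standard $L(4,1)$ is surgery on an unknot with two stabilizations of the same sign, and its rational ball filling \cite{Mc} does not split. The standard $L(p^2,p-1)$ is surgery on a chain whose first unknot has $p$ stabilizations, and its rational ball filling \cite{Lis} does not split along that unknot. So no fixed number of stabilizations can suffice. Uniqueness results which allow a single sign have been proved for particular families, by means of planar open books or of caps which lead to rational or ruled surfaces; see for instance \cite{Mc,OO,KL,Pl2}.

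Our main result holds for every link in every contact 3-manifold, and it makes no assumption on signs.

\begin{theorem}\label{thm:main}
Let $L=L_1\cup\dots\cup L_k$ be a Legendrian link in $(M,\xi)$. There is a constant $c=c(M,\xi,L)$ with the following property. Let $L'$ be obtained by stabilizing each $L_i$ a total of $m_i\geq 0$ times, with any signs. Then every weak filling $W$ of $M(L')$ splits along the union of those components $L_i'$ for which
\[
m_i>5\,b_2^+(W)+c .
\]
\end{theorem}

The lens spaces above show that $c$ must depend on $(M,\xi,L)$. Theorem~\ref{thm:sharp} will show that the linear term in $b_2^+(W)$ is needed too, even for Stein fillings.

Here is the idea of the proof. Undoing $m$ stabilizations of one sign is a toric symplectic cobordism which contains a chain of $m-1$ spheres of square $-2$. Its outgoing end does not depend on $m$, so we may close it with a fixed cap. When $m$ is large compared with $b_2^+$, the chain does not fit into the minimal model of the resulting closed manifold. This forces an exceptional sphere to meet one end of the chain. The part of this sphere which lies in $W$ is a symplectic disk, and after inflating along it we find the Lagrangian cocore.

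Several ingredients come from earlier work. The cobordism is built from the symplectic 2-handles of Gay \cite{Ga}, whose cocores are used to study positive contact surgeries in \cite{CET,MT}. Applying Taubes' theorems to a capped filling is the method of \cite{OO,Sti,LMY}, and Evans--Smith \cite{ES} play chains of spheres against exceptional curves in order to bound Wahl singularities.

\begin{remark}
Theorem~\ref{thm:menke} also has a version for exact fillings. Our results apply to exact and Stein fillings, but their conclusions are about weak fillings up to deformation. We do not prove that the piece which remains after splitting an exact filling is exact.
\end{remark}

\subsection{Smooth splittings}
A filling which splits contains the cocores of the handles. These are disjoint disks bounded by the belt circles, and they induce a framing on those circles, which we call the \emph{cocore framing}. After one stabilization, this smooth condition is the only obstruction to splitting.

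\begin{theorem}\label{thm:smooth}
Let $L\subset(M,\xi)$ be a Legendrian link, each component of which is a stabilization. A weak filling $W$ of $M(L)$ splits along $L$ if and only if the belt circles bound disjoint smoothly embedded disks in $W$ which induce the cocore framings.
\end{theorem}

\begin{corollary}\label{cor:unique-form}
Let $X$ be a 4-dimensional Stein handlebody whose 2-handles are all attached along stabilized knots. Up to a diffeomorphism of $X$, every symplectic form on $X$ which weakly fills the contact manifold $\partial X$ is deformation equivalent to the Stein form.
\end{corollary}
\begin{proof}
Suppose $X$ has one 0-handle and $g$ 1-handles. By Theorem~\ref{thm:smooth}, the given filling is obtained by attaching the 2-handles to a weak filling $W_0$ of $\#^g(S^1\times S^2)$, and $\chi(W_0)=1-g$. This contact manifold has a planar open book with trivial monodromy, so $W_0$ is a blow-up of the standard filling, compatibly with the open book \cite{NW}. The Euler characteristic shows that there are no blow-ups.
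\end{proof}

\subsection{Universally tight tori}
Let $L_0\sqcup L_1$ be a two-component Legendrian link which meets every component of a closed, possibly disconnected, contact manifold $(M',\xi')$. Stabilize $L_0$ a total of $m$ times to obtain $L_0'$, and let $Y_m$ be the contact manifold produced by attaching a round symplectic 1-handle along $L_0'\sqcup L_1$. Next to the belt torus, $Y_m$ contains a continued fraction block with $m$ basic slices. The block is universally tight when the stabilizations have one sign.

\begin{corollary}\label{cor:tori}
There is a constant $c$, independent of $m$, such that every weak filling $W$ of $Y_m$ with $m>5b_2^+(W)+c$ is deformation equivalent to the result of attaching this round handle to a (possibly disconnected) weak filling of $(M',\xi')$.
\end{corollary}
\begin{proof}
The round handle consists of a Weinstein 1-handle followed by a Weinstein 2-handle along $L_0'\#L_1$ \cite{Av}. This knot is an $m$-fold stabilization of $L_0\#L_1$. Remove the 2-handle by Theorem~\ref{thm:main}, and then remove the 1-handle by Eliashberg's theorem that fillings of a contact connected sum arise by 1-handle attachment \cite{El}.
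\end{proof}

\subsection{Classification of fillings}
To apply Theorem~\ref{thm:main} to all fillings of all stabilizations of $L$, it is enough to bound $b_2^+$ for one contact manifold.

\begin{corollary}\label{cor:finite}
Suppose that $b_2^+$ is bounded on the weak fillings of $M(L)$. Then there is an $N$ such that, for every stabilization $L'$ of $L$, every weak filling of $M(L')$ splits along all the components which were stabilized more than $N$ times. Thus the fillings of all the manifolds $M(L')$ are obtained, by specified handle attachments, from the fillings of finitely many contact manifolds.
\end{corollary}

The hypothesis holds, with $b_2^+=0$, when $M(L)$ is planar \cite{Et2} or an L-space \cite{OS2}. This covers each fixed shape of the Seifert diagrams in \cite{CL}, including the universally tight and canonical structures at which the reductions there end.

\begin{corollary}\label{cor:s3}
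Let $L\subset(S^3,\xi_{\std})$ be a Legendrian knot of Seifert genus $g$, and let $L'$ be an $m$-fold stabilization of $L$. Every weak filling $W$ of $S^3(L')$ with $m>5b_2^+(W)+c$ is deformation equivalent to a blow-up of the Stein trace of $L'$. If
\[
\tb(L)+|\rot(L)|\leq 1-2g ,
\]
then this is true of every weak filling as soon as $m>c$.
\end{corollary}

By \cite{Pl1}, the inequality holds for every Legendrian representative of a knot with $\tau=-g$, such as a negative knot.

\subsection{Fillings which do not split}
Theorem~\ref{thm:menke} can fail for every number of stabilizations of one sign. In the following example, Theorem~\ref{thm:main} gives the correct order of growth for the smallest filling.

\begin{theorem}\label{thm:sharp}
There are an overtwisted contact manifold $(M,\xi)$, a Legendrian knot $L\subset M$ and a constant $C$ such that, for every $m\geq0$, the manifold $M(S_-^m(L))$ has a Stein filling with $b_2\leq 9m+C$. None of its weak fillings splits, and each of them has $b_2^+\geq m/5-C$.
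\end{theorem}

\subsection{Surface singularities}
Let $\Gamma$ be the dual graph of a good resolution of a normal surface singularity, and let $v$ be a vertex. Let $\Gamma_n$ be obtained from $\Gamma$ by lowering the self-intersection number at $v$ by $n$.

\begin{theorem}\label{thm:sing}
Suppose that $v$ has positive genus or lies on a cycle of $\Gamma$. Then for all sufficiently large $n$, no normal surface singularity with graph $\Gamma_n$ is smoothable.
\end{theorem}

For a graph with one vertex, compare Pinkham's results on cones over curves of large degree \cite{Pi}. The classical numerical obstructions to smoothing require the singularity to be Gorenstein; see \cite{Ste} and the survey in \cite{PP}. Theorem~\ref{thm:sing} has no analytic hypothesis.

\section{Proofs}

\subsection{A toric description of stabilization}\label{sec:model}
Give $T^2\times[0,\pi)$ the contact form $\cos r\,d\theta_1+\sin r\,d\theta_2$, and collapse the $\theta_2$-circles at $r=0$ by a contact cut \cite{Le}. The result is a tight open solid torus. We write $\lambda$ and $\mu$ for the classes of the $\theta_1$- and $\theta_2$-circles. Perturb the torus $r=\pi/2$ slightly to a convex torus with two dividing curves, and let $U$ be the solid torus it bounds. With $\rho=\tan r$, the solid torus $U$ contains the region $0\leq\rho\leq3$, where we use the contact form
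\[
\alpha=d\theta_1+\rho\,d\theta_2 .
\]
For $m\geq1$ the torus $T_m=\{\rho=1/m\}$ is foliated by Legendrian circles in the class $\lambda-m\mu$. For $n\geq 1$, let $U(n)$ be obtained from $U$ by deleting $\{\rho<1/n\}$ and collapsing the leaves of $T_n$. This is a tight solid torus to which $\alpha$ descends. The next lemma is standard; compare \cite{Ga,BE}.

\begin{lemma}\label{lem:model}
Let $L$ be a Legendrian knot, and let $S$ be one of $S_+$ and $S_-$. A standard neighborhood of $L$ can be identified with $U$ in such a way that, for all $m\geq0$, Legendrian surgery on $S^m(L)$ replaces $U$ by $U(m+1)$. The belt circle is smoothly isotopic to the core of $U(m+1)$, with cocore framing $\mu$. If $m\geq1$, it is Legendrian isotopic to a leaf of $T_m\subset U(m+1)$.
\end{lemma}
\begin{proof}
A solid torus with two longitudinal dividing curves has a unique tight contact structure, which is a standard neighborhood of a Legendrian knot \cite{Ho}. This identifies $U$ with a neighborhood of $L$. It also shows that a convex perturbation of $T_m$ bounds a standard neighborhood of a leaf of $T_m$, both in $U$ and in $U(m+1)$.

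In $U$, consecutive members of this sequence of convex tori, beginning with $\partial U$, cobound basic slices. These have a common sign because $U$ is universally tight. So the leaves of $T_m$ are the $m$-fold stabilizations of $L$ with that sign \cite{EH1}. Using the opposite orientation of $L$ gives the other sign.

Legendrian surgery replaces the $m$th neighborhood by the tight solid torus with meridian $\lambda-(m+1)\mu$, and this gives $U(m+1)$. The new solid torus is a standard neighborhood of the belt circle, and the old meridian $\mu$ is the boundary of a parallel cocore.
\end{proof}

\subsection{Closing up a filling}\label{sec:closed}
Throughout this subsection and the next, each component $L_i'$ is obtained from $L_i$ by $m_i\geq1$ stabilizations of one sign, which may depend on $i$. Choose neighborhoods $U_i$ as in Lemma~\ref{lem:model}, and a contact form on $M$ which equals $d\theta_1+\rho\,d\theta_2$ on $\{\rho\leq3\}\subset U_i$. It descends to contact forms $\alpha$ on $Y=M(L')$ and $\alpha_0$ on $Y_0=M(L)$.

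Let $(W,\omega)$ be a weak filling of $Y$. The class of $\omega|_Y$ has a representative $\Omega$ which vanishes on the solid tori $U_i(m_i+1)$. After adding a collar and rescaling \cite[Section 2]{MNW}, we may form the completion
\[
\widehat W=W\cup\big([1,\infty)\times Y\big),\qquad \omega=d(s\alpha)+\Omega\ \text{ on the end},
\]
where $s\,d\alpha+\Omega$ is positive on the contact planes for all $s\geq1$. The graph of any smooth function $Y\to[1,\infty)$ then bounds a weak filling which is deformation equivalent to $W$.

\subsubsection{The cobordism}
Fix $i$, and write $m=m_i$ and $n=m+1$. Over the part $\rho\leq3$ of $U_i(n)$, put $x_1=s$ and $x_2=s\rho$. Then $\omega=dx_1\wedge d\theta_1+dx_2\wedge d\theta_2$ is toric, with moment image
\[
\{x_1\geq1,\ x_1/n\leq x_2\leq3x_1\}.
\]
Consider the affine functions
\[
f_j=jx_2-x_1+\tfrac12(n-j)(n-j+1),\qquad 1\leq j\leq n .
\]
The inequality $f_n\geq0$ already holds. Perform symplectic cuts to impose $f_j\geq0$ for $j<n$. This only affects the region where $\rho\leq 1$ and $s\geq n$. The new moment image has edges $e_j\subset\{f_j=0\}$ with inward normals $\nu_j=(-1,j)$, and $e_j$ meets $e_{j+1}$ at height $x_2=n-j$. Consecutive normals form a basis of $\mathbb Z^2$, so the cut is smooth.

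For $1\leq j\leq m$, let $C_j=C_j^i$ be the symplectic surface over $e_j$. Then $C_1$ is a plane. Since $\nu_{j-1}+\nu_{j+1}=2\nu_j$, the surfaces $C_2,\dots,C_m$ are spheres of square $-2$. Consecutive surfaces meet once, orthogonally. Let $p\in C_m$ be the point over $e_m\cap e_n$.

Doing this for every $i$ turns $\widehat W$ into a symplectic manifold $\widehat V$. Put $Q=\bigcup_{i,j}C^i_j$. Notice that $\widehat V\setminus Q$ is an open subset of $\widehat W$.

We will also use the coordinates
\begin{equation}\label{eq:coords}
w=x_2,\quad u=nx_2-x_1,\quad \varphi=n\theta_1+\theta_2,\quad \psi=-\theta_1
\end{equation}
on $\widehat W$. In them $s\alpha=w\,d\varphi+u\,d\psi$, the cylinder over the core of $U(n)$ is $\{u=0\}$, and the cone over $T_m$ is $\{u=w\}$. They cover the region $\{w\geq2,\ 0\leq u\leq 3w/2\}$. The framing $\mu$ of the core is given by $\psi=\text{const}$. In $\widehat V$, the circle $\{u=0,w=1\}$ has been collapsed to $p$.

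\begin{lemma}\label{lem:framing}
Suppose that an embedded sphere $B\subset\widehat V$ meets $Q$ only at $p$, and agrees with $\{u=0\}$ near $p$. Then $B\cdot B=-1$ if and only if the normal framing $\mu$ extends over the disk $B\setminus\{p\}$.
\end{lemma}
\begin{proof}
The number $B\cdot B$ is the relative Euler number of $\mu$ on this disk, plus a contribution from $p$ which does not depend on $B$. To find that contribution, close off $e_n$ torically by an edge with inward normal $(0,1)$. In this model $\mu$ extends, and the square is $-1$ because $(0,1)+\nu_{n-1}=\nu_n$.
\end{proof}

For large $s$, reparametrize the cut region by
\[
x_1=s,\qquad x_2=s\rho-\tfrac12m(m+1)\chi(\rho),\qquad 1\leq\rho\leq3,
\]
where $\chi$ is nonincreasing, equals $1$ near $\rho=1$, and vanishes for $\rho\geq2$. This identifies the end of $\widehat V$ with $[s_0,\infty)\times Y_0$. The symplectic form becomes $d(s\alpha_0)+\Omega_0$ for a closed 2-form $\Omega_0$ on $Y_0$. The plane $C_1^i$ becomes the cylinder over the core $K_i$ of $U_i(1)$, which is a Reeb orbit of $\alpha_0$.

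Truncating at a large level $s=R$ therefore gives a weak filling $V$ of $Y_0$ which contains $W$. Smoothly, $V$ is obtained from $W$ by attaching $\sum m_i$ 2-handles, one for each new vertex.

\subsubsection{The cap}
Fix a connected concave cap $(P,\omega_P)$ for $Y_0$, with a collar $[1,2]\times Y_0$ on which $\omega_P=d(\sigma\alpha_0)$. We require that $b_2^+(P)\geq2$ and that $H_1(Y_0;\mathbb Z)\to H_1(P;\mathbb Z)$ vanishes. To obtain such a cap, kill $H_1(Y_0)$ with Weinstein 2-handles and then apply \cite{EH2}. It does not depend on $W$ or on the $m_i$.

By duality, $H^2(P;\mathbb R)\to H^2(Y_0;\mathbb R)$ is onto. So, as in \cite{Et1}, the form $\Omega_0$ extends from the collar to a closed form $\Omega_P$ on $P$. For large $R$ the form $R\omega_P+\Omega_P$ is symplectic. Setting $s=R\sigma$, we obtain a closed symplectic manifold
\[
Z=V\cup_{Y_0}P .
\]

The spheres $C^i_j$ span a negative definite subspace of $H_2(Z;\mathbb Q)$ of rank $\sum(m_i-1)$. This subspace and the images of $H_2(W)$ and $H_2(P)$ are mutually orthogonal. By the handle count and the Mayer--Vietoris sequence, their sum has codimension at most $k+b_1(Y_0)$. Hence
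\begin{equation}\label{eq:bplus}
2\leq b_2^+(Z)\leq b_2^+(W)+\kappa_0,\qquad \kappa_0:=k+b_1(Y_0)+b_2^+(P).
\end{equation}

Finally, fix smoothly embedded, connected, oriented surfaces of positive genus in $P$ which are bounded by the $K_i$ and are cylindrical in the collar. Adding the disks $C_1^i\cap V$ gives closed surfaces $\Sigma^i\subset Z$. Their genera and self-intersection numbers do not depend on $W$ or on the $m_i$, since the framing which $C_1^i$ induces on $K_i$ is determined by $\nu_1$ and $\nu_2$. We have $\Sigma^i\cdot C_2^i=1$ when $m_i\geq2$, and $\Sigma^i$ is disjoint from all the other spheres.

\subsection{From exceptional spheres to handles}\label{sec:criterion}
We work with homology modulo torsion. Let $\E\subset H_2(Z)$ be the set of classes of embedded symplectic spheres of square $-1$. These are the facts about $Z$ that we need.

\begin{theorem}\label{thm:facts}
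Let $Z$ be a closed symplectic 4-manifold with $b_2^+(Z)\geq2$.
\begin{enumerate}
\item The classes in $\E$ are pairwise orthogonal. For any tame $J$, each of them is represented by a stable $J$-holomorphic curve of genus zero \cite{Mc}.
\item Every smoothly embedded sphere of square $-1$ represents $\pm E$ for some $E\in\E$ \cite{Ta,Li}.
\item Every negative definite subspace of $\E^\perp$ has rank at most $5b_2^+(Z)+4$.
\item If $\Sigma\subset Z$ is a smoothly embedded, closed, connected, oriented surface of genus $g\geq1$, then $\sum_{E\in\E}|E\cdot\Sigma|\leq 2g-2-\Sigma\cdot\Sigma$.
\end{enumerate}
\end{theorem}

Statement (3) is Taubes' inequality $0\leq c_1^2=4-4b_1+5b_2^+-b_2^-$ for the minimal model \cite{Ta}, whose second homology is $\E^\perp$. For (4), recall that $Z$ has simple type and that every class $K_{\min}+\sum\pm E$ is a Seiberg--Witten basic class \cite{Ta,FS}. Here $K_{\min}$ is the canonical class of the minimal model. Now apply the adjunction inequality \cite{MST,OS1} with the best choice of signs.

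\begin{lemma}\label{lem:confine}
For large $R$ there is a tame almost complex structure $J$ on $Z$, making $Q\cap V$ holomorphic, with the following property. If $E\in\E$ is orthogonal to $H_2(P)$, then every stable $J$-curve of genus zero in the class $E$ lies in $V$. Each of its nonconstant components either covers one of the spheres $C^i_j$ or has $c_1>0$. Moreover $E\cdot\Sigma^i\geq0$ for all $i$.
\end{lemma}
\begin{proof}
On $P$, take $J$ compatible with $\omega_P$ and cylindrical for $\alpha_0$ on the collar. It is tamed by $R\omega_P+\Omega_P$ for large $R$, and the cylinders over the $K_i$ are holomorphic. Extend $J$ over $V$ so that $Q\cap V$ is holomorphic, and take it to be generic on $\operatorname{int}(V)\setminus Q$.

Choose a function $f(\sigma)$ which vanishes to infinite order at $1$, equals $\sigma$ near $2$, and satisfies $f,f'>0$ on $(1,2]$. Let $\eta$ be the closed 2-form which is $0$ on $V$, is $d(f\alpha_0)$ on the collar, and is $\omega_P$ on the rest of $P$. It is positive on complex lines in $\operatorname{int}(P)$. It is Poincar\'e dual to a class from $H_2(P;\mathbb R)$, so it evaluates to zero on $E$. A $J$-curve in the class $E$ therefore lies in $V$.

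Consider a simple $J$-sphere in $V$ which is not one of the spheres $C^i_j$. It cannot share an open set with $C^i_1$, since by unique continuation it would then enter the collar. It cannot lie in $\partial V$, whose complex tangencies form a contact structure. So it has an injective point in $\operatorname{int}(V)\setminus Q$. It is thus regular, and its index $2c_1-2$ is nonnegative. The last assertion follows from positivity of intersections, because $\Sigma^i$ is holomorphic in a neighborhood of $V$.
\end{proof}

\begin{proposition}\label{prop:criterion}
Let $I\subset\{1,\dots,k\}$. Suppose that for each $i\in I$ there is a class $E^i\in\E$, orthogonal to $H_2(P)$, which has intersection number $1$ with $C^i_{m_i}$ and $0$ with every other $C^l_j$. Here intersection with $C_1^l$ means intersection with $\Sigma^l$. Then $W$ splits along $\bigcup_{i\in I}L_i'$.
\end{proposition}
\begin{proof}
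\emph{Step 1: an embedded sphere.} Write $E=E^i$, and represent it by a stable curve as in Lemma~\ref{lem:confine}. We have $c_1(E)=1$, while $c_1$ vanishes on the spheres in $Q$. So exactly one nonconstant component $B$ is not contained in $Q$, and it is simple with $c_1(B)=1$. Write $[B]=E-N$, where $N$ is a nonnegative combination of the spheres in $Q$. The adjunction formula gives
\[
-1\leq B\cdot B=-1-2E\cdot N+N\cdot N .
\]
By hypothesis $E\cdot N\geq0$, and the spheres span a negative definite lattice. Hence $N=0$ and $B$ is embedded. By positivity of intersections, $B$ meets $Q$ in a single transverse point of $C^i_{m_i}$, and the spheres obtained for different $i$ are disjoint. The remaining steps take place in disjoint regions for different $i$, so we drop the index.

\emph{Step 2: a symplectic plane.} A Hamiltonian isotopy which preserves $C_m$, supported near an arc in $C_m$, moves the intersection point to $p$. The intersection is transverse and positive, so a local isotopy through symplectic surfaces makes $B$ agree with $\{u=0\}$ near $p$, without creating new intersections; compare \cite[Lemma 2.3]{Go}. Then
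\[
\Delta=(B\setminus\{p\})\cup\{u=0,\ w\geq1\}
\]
is a properly embedded symplectic plane in $\widehat W$. By Lemma~\ref{lem:framing}, the framing $\mu$ extends over $\Delta$.

Choose $w_1\geq2$ so large that the regions $\{w\geq w_1,\ u\leq3w/2\}$ miss all the disks $B\setminus\{p\}$. Define $a\in\mathbb R$ by requiring that the disk in $\Delta$ bounded by $\{u=0,\ w=w_1\}$ have area $2\pi(w_1-a)$. Apply Moser's theorem and the symplectic neighborhood theorem, both relative to the end. For small $\delta>0$, they extend the coordinates \eqref{eq:coords} to a region
\[
\mathcal U=\{w\geq a,\ u<\delta\}\cup\{w\geq w_1,\ u\leq3w/2\}\subset\widehat W
\]
on which $\omega=dw\wedge d\varphi+du\wedge d\psi$. The first set is a neighborhood $\mathbb C\times D^2$ of $\Delta$, with the $\varphi$-circles collapsed at $w=a$.

Fix $R'>w_1+\delta$. Replace $W$ by the region below a graph which encloses $\{a\leq w\leq w_1,\ u<\delta\}$ and meets $\mathcal U$ in $\{w=R'\}$. On this part of $\partial W$ the contact structure is $\ker\big(d\varphi+(u/R')\,d\psi\big)$.

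\emph{Step 3: a Lagrangian disk.} Let $G(u)$ be a nondecreasing function which is $0$ near $u=0$ and is $1$ for $u\geq\delta/2$. We inflate along $\Delta$ by setting
\[
\omega_t=\omega+t\,G'(u)\,du\wedge d\psi,\qquad 0\leq t\leq t_1:=w_1-a .
\]
These forms are symplectic, and on $\{w=R'\}$ they restrict to positive multiples of $du\wedge d\psi$. So they are positive on every contact structure
\[
\xi_h=\ker\big(d\varphi+h(u)\,d\psi\big),\qquad h(0)=0,\quad h'>0,\quad h=u/R'\text{ near }u=3R'/2 .
\]
Thus $(W,\omega_{t_1})$, as a weak filling of any $\xi_h$, is deformation equivalent to the original filling.

Now put
\[
z_1=\sqrt{2(w-a)}\,e^{\mathrm i\varphi},\qquad z_2=\sqrt{2(u+t_1G(u))}\,e^{\mathrm i\psi}.
\]
These functions embed $(\mathcal U,\omega_{t_1})$ symplectically in $\mathbb C^2$. The image contains the whole Lagrangian plane $z_2=\bar z_1$. Indeed, this plane is given by $\psi=-\varphi$ and $w=a+u+t_1G(u)$. Its points with $u<\delta$ lie in the first set defining $\mathcal U$. Its points with $u\geq\delta$ satisfy $w=u+w_1$, and so lie in the second. The plane therefore meets $W$ in a Lagrangian disk $D$, whose boundary lies at $u_*=R'-w_1$.

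Choose $h$ to equal $(u+t_1G(u))/(R'-a)$ on a neighborhood of $[0,u_*]$. This is possible because that function takes the value $1<3/2$ at $u_*<R'$. Near $D$, the radial Liouville field of $\mathbb C^2$ is then tangent to $D$, is transverse to $\partial W$, and induces $\xi_h$. The reparametrization $u\mapsto R'h(u)$ carries $\xi_h$ to the original contact structure. Since $h(u_*)=1$, it carries $\partial D$ to a leaf of $\{u=w\}=T_m$. By Lemma~\ref{lem:model}, $\partial D$ is Legendrian isotopic to the belt circle.

\emph{Step 4: the handle.} Removing a standard neighborhood of such a Lagrangian disk leaves a filling of the contact $(+1)$-surgery on its boundary. Up to deformation, the original filling is recovered by attaching a Weinstein 2-handle whose cocore is the disk \cite{EGL,CET}. This construction changes the Liouville form only near the disk, so it applies to our weak filling. Finally, contact $(+1)$-surgery on the belt circle undoes the surgery on $L_i'$, and the attaching circle of the handle is $L_i'$.
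\end{proof}

\subsection{Many stabilizations}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first reduce to the setting of Section~\ref{sec:closed}. Components with stabilizations of both signs are split off by Theorem~\ref{thm:menke}. This does not increase $b_2^+$, and their handles can be reattached at the end in any order. Surgery on the unstabilized components is absorbed into $M$. There are only finitely many possibilities for these two sublinks and for the signs on the remaining components, so it is enough to find a constant for each possibility.

Choose smoothly embedded, closed, connected surfaces $A_1,\dots,A_q\subset\operatorname{int}(P)$ of positive genus which generate $H_2(P)$. Let $\kappa_1\geq0$ be an upper bound for the numbers $2g(\Sigma)-2-\Sigma\cdot\Sigma$, as $\Sigma$ ranges over the $A_l$ and the $\Sigma^l$. Set
\[
c=5\kappa_0+\kappa_1+5 .
\]
This does not depend on $W$ or on the $m_i$. Suppose $m=m_i>5b_2^+(W)+c$, and write $C_j=C_j^i$. We will find a class $E^i$ as in Proposition~\ref{prop:criterion}.

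Consider any embedded symplectic sphere $C\subset Z$ of square $-2$. We claim that
\begin{equation}\label{eq:dichotomy}
[C]\in\E^\perp\qquad\text{or}\qquad [C]=E-E'\ \text{ for distinct }E,E'\in\E .
\end{equation}
The reflection $x\mapsto x+(x\cdot C)C$ is induced by a diffeomorphism of $Z$, so by Theorem~\ref{thm:facts}(2) it preserves $\pm\E$. If $d=E\cdot C\neq0$ for some $E\in\E$, it follows that $d[C]=\pm E'-E$ with $E'\in\E$. Taking squares shows that $E'\neq E$ and $d=\pm1$. Since $c_1(C)=0$, the classes $E$ and $E'$ occur with opposite signs. This proves \eqref{eq:dichotomy}.

By \eqref{eq:bplus} we have $m-1>5b_2^+(Z)+4$. Theorem~\ref{thm:facts}(3) then shows that one of $C_2,\dots,C_m$ is not in $\E^\perp$. That sphere is a difference of exceptional classes, so its neighbors in the chain are not in $\E^\perp$ either. Continuing along the chain, we find that each of $C_2,\dots,C_m$ is such a difference.

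Regard $E-E'$ as an arrow from $E$ to $E'$. Two arrows have intersection number $0$ exactly when they are disjoint. They have intersection number $1$ exactly when they share a single endpoint, which is the head of one and the tail of the other. Our chain is therefore a directed path. That is, there are distinct $E_1,\dots,E_m\in\E$ and a sign $\epsilon$ with
\[
[C_j]=\epsilon\,(E_{j-1}-E_j),\qquad 2\leq j\leq m .
\]

If a class is orthogonal to $C_2,\dots,C_m$, it has the same intersection number with each of $E_1,\dots,E_m$. For the surfaces $A_l$, and for $\Sigma^l$ with $l\neq i$, this number is zero by Theorem~\ref{thm:facts}(4), because $m>\kappa_1$. For the spheres in the other chains it is zero by \eqref{eq:dichotomy}, because $m\geq3$. In particular, every $E_j$ is orthogonal to $H_2(P)$.

The surface $\Sigma^i$ is orthogonal to $C_3,\dots,C_m$, and $m-1>\kappa_1$. The same argument gives $E_2\cdot\Sigma^i=\dots=E_m\cdot\Sigma^i=0$. Hence
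\[
1=C_2\cdot\Sigma^i=\epsilon\,E_1\cdot\Sigma^i .
\]
Lemma~\ref{lem:confine} says that $E_1\cdot\Sigma^i\geq0$, so $\epsilon=1$. It follows that $E_m\cdot C_m=1$, and that $E_m\cdot C_j=0$ for $2\leq j<m$. Thus $E^i=E_m$ satisfies the hypotheses of Proposition~\ref{prop:criterion}, which completes the proof.
\end{proof}

\subsection{Smooth splittings}
\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
If $W$ splits, the cocores are the required disks. For the converse, destabilize each component once, and carry out Section~\ref{sec:closed} with every $m_i=1$. Then $Q$ consists of the planes $C_1^i$ alone.

We may assume that the given disks are bounded by the cores of the solid tori $U_i(2)$. Extend the $i$th disk along $\{u=0\}$ to the point $p$. By Lemmas~\ref{lem:model} and~\ref{lem:framing}, this gives a smoothly embedded sphere of square $-1$ in $V$. It meets $\Sigma^i$ once, transversely, and misses the other $\Sigma^l$.

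By Theorem~\ref{thm:facts}(2), one orientation of this sphere represents a class $E^i\in\E$. This class is orthogonal to $H_2(P)$ and has $E^i\cdot\Sigma^i=\pm1$. Lemma~\ref{lem:confine} shows that the sign is positive, so Proposition~\ref{prop:criterion} applies.
\end{proof}

\subsection{Classification of fillings}
\begin{proof}[Proof of Corollary~\ref{cor:finite}]
Apply the construction of $V$ in Section~\ref{sec:closed} to one stabilization of one component, with the other surgeries absorbed into $M$. It embeds any weak filling into a weak filling for the link with that stabilization removed. By repeating this, we embed every weak filling of $M(L')$ into a weak filling of $M(L)$. So a bound $b$ on $b_2^+$ for $M(L)$ holds for every $M(L')$, and we may take $N=5b+c$. The link which remains after splitting is a sublink of $L$ with at most $N$ stabilizations on each component, and there are finitely many of these.
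\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:s3}]
The first assertion follows from Theorem~\ref{thm:main}, since the weak fillings of $(S^3,\xi_{\std})$ are blow-ups of the ball, up to deformation \cite{El,Mc}.

For the second, note that stabilization does not increase $\tb+|\rot|$. Put
\[
N=1-\tb(L'),\qquad j=\tfrac12\big(N-|\rot(L')|\big),
\]
so that $N>0$ and $g\leq j\leq N/2$. The manifold $-S^3(L')$ is $N$-surgery on the mirror of $L$. The first Chern class of the trace evaluates to $\pm\rot(L')$, so the $\mathrm{Spin}^c$ structure of the contact structure has label $\pm j$. Since $j\geq g$, the large surgery formula \cite{OS3} shows that reduced Heegaard Floer homology vanishes in this $\mathrm{Spin}^c$ structure.

We now argue as in \cite[Theorem 1.4]{OS2}. If a weak filling had $b_2^+>0$, then adding a cap with $b_2^+>0$ would give a closed symplectic manifold whose nonzero mixed invariant factors through the zero group. So every weak filling has $b_2^+=0$, and the first assertion applies.
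\end{proof}

\subsection{Fillings which do not split}
The last two proofs use another description of the manifolds $M(S^m(L))$. Let $K$ be a transverse knot in a contact manifold $X$, with coordinates near $K=\{\rho=0\}$ in which the contact form is $d\theta_1+\rho\,d\theta_2$. Replace $K$ by a torus, and extend the same formula to negative $\rho$. For $n\geq1$, let $X_n$ be the contact manifold obtained by stopping at $\rho=-n$ and collapsing the leaves there, which lie in the class $\mu+n\lambda$.

\begin{lemma}\label{lem:limit}
There are a contact manifold $(M,\xi)$ and a Legendrian knot $L\subset M$ such that $X_n=M(S_-^{n-1}(L))$ for all $n\geq1$. Smoothly, $M$ is the Dehn filling of the exterior of $K$ along $\lambda$, and $L$ is the core of the filling.
\end{lemma}
\begin{proof}
On $\{\rho<0\}$ put $\theta_1'=-\theta_2$, $\theta_2'=\theta_1$ and $\rho'=-1/\rho$. The contact structure becomes $\ker(d\theta_1'+\rho'd\theta_2')$. Define $M$ by extending to $\rho'=0$ and collapsing the $\theta_2'$-circles. Then $M$ contains a copy of $U$, and $X_n$ is obtained by replacing it with $U(n)$. Now apply Lemma~\ref{lem:model}, with $L$ oriented so that the stabilizations are negative.
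\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
We use the conjugation trick by which arbitrarily long positive factorizations are produced in \cite{DKP,BMV}. Let $F$ be a surface of genus two with one boundary component. Let $\gamma_1,\gamma_2,\gamma_3$ be a chain of curves in $F$ whose neighborhood is bounded by nonseparating curves $d$ and $e$. Write $t_1,t_2,t_3,t_d,t_e$ for the right-handed Dehn twists about these curves. The chain relation can be written as
\[
t_dt_e=t_1^2\,\beta\,t_3,\qquad \beta=t_2t_1^2t_2t_3t_2t_1^2t_2 .
\]
The elements $t_1,t_3,t_d,t_e$ commute, and hence commute with $\beta$. With $A=t_1t_d^{-1}$ and $B=t_et_3^{-1}$, the relation says that $\beta t_1=BA^{-1}$.

Neither $e\cup\gamma_3$ nor $\gamma_1\cup d$ separates $F$. So there is a mapping class $\phi$ with $\phi(e)=\gamma_1$ and $\phi(\gamma_3)=d$. After multiplying by a power of the boundary twist, we may assume that $\phi$ is a product of $\ell$ right-handed twists about nonseparating curves. Since $\phi B\phi^{-1}=A$, we have
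\[
\phi\,\beta^nt_1^n=\phi B^nA^{-n}=A^n\phi A^{-n}.
\]
Conjugating by $A^{-n}$ gives
\[
\phi\,t_1^{-n}=(A^{-n}\phi A^n)\,\beta^n .
\]
The right side is a product of $\ell+9n$ right-handed twists about nonseparating curves. So the open book $(F,\phi\,t_1^{-n})$ has a Stein filling with $b_2\leq\ell+9n$.

Let $X$ be supported by $(F,\phi)$, and let $\Lambda\subset X$ be a Legendrian realization of $\gamma_1$ on a page. Then $(F,\phi\,t_1^{-n})$ supports contact $(+1/n)$-surgery on $\Lambda$. Identify a neighborhood of $\Lambda$ with $U$, and let $K$ be its transverse core. This contact surgery agrees with the inadmissible transverse surgery $X_n$ \cite{Co}. By Lemma~\ref{lem:limit} it is $M(S_-^{n-1}(L))$.

In $M$, a Legendrian push-off of $\Lambda$ on $\partial U$ bounds a meridian disk of the Dehn filling, and this disk induces the contact framing. So $M$ is overtwisted and has no weak filling. Therefore no weak filling $W$ of $M(S_-^m(L))$ splits, and Theorem~\ref{thm:main} gives $m\leq5b_2^+(W)+c$.
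\end{proof}

\subsection{Surface singularities}
\begin{proof}[Proof of Theorem~\ref{thm:sing}]
After blowing up, we may assume that any two exceptional curves meet at most once.

We first describe the links. The link $X$ of $\Gamma$ is a union of circle bundles, one for each vertex, and of thickened tori, one for each edge. Gay--Stipsicz \cite{GS} construct a contact form on $X$ which is a constant multiple of a connection form on each circle bundle. On each thickened torus, its Reeb field is a nonnegative combination of the two adjacent fiber directions. Park--Stipsicz \cite[Section 3]{PS} prove, using only this description of the Reeb field, that such a form defines the canonical contact structure.

Let $K$ be a fiber over $v$, with $\lambda$ the class of a nearby fiber. Passing from $X$ to $X_n$ preserves the description above and lowers the Euler number at $v$ by $n$. So $X_n$ is the link of $\Gamma_n$ with its canonical contact structure. By Lemma~\ref{lem:limit} it equals $M(S_-^{n-1}(L))$, for fixed $M$ and $L$.

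Next we bound the geometric genus $p_g$ independently of $n$ and of the analytic type. Denote the exceptional curves by $H_y$ and the canonical class of the resolution by $\mathcal K$. Choose a cycle $D=\sum d_yH_y$ on $\Gamma$, with all $d_y\geq1$, such that $-D\cdot H_y\geq\mathcal K\cdot H_y$ for every $y$. The same inequalities hold on $\Gamma_n$, since at $v$ the two sides increase by $nd_v$ and by $n$. Grauert--Riemenschneider vanishing gives $H^1(\mathcal O(-D))=0$, so $p_g=h^1(\mathcal O_D)$. Fix a sequence $0=D_0<\dots<D_q=D$ with $D_{l+1}=D_l+H_{y_l}$. The associated exact sequences and Riemann--Roch give
\[
p_g\leq\sum_l h^1\big(\mathcal O_{H_{y_l}}(-D_l)\big)\leq\sum_l\big(g(H_{y_l})+\max\{0,D_l\cdot H_{y_l}\}\big).
\]
The last sum does not increase with $n$.

A Milnor fiber $W$ is a Stein filling of the canonical contact structure. It satisfies $b_2^+(W)\leq2p_g$ \cite{Ste} and $b_1(W)=0$ \cite{GrS}. For large $n$, Theorem~\ref{thm:main} therefore shows that $W$ is obtained from a weak filling $W_0$ of $M$ by attaching a 2-handle along the core of the Dehn filling.

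By the hypothesis on $v$, there is a nonseparating torus in $X$ which contains $K$ and is a union of fibers over $v$. Its intersection with the exterior of $K$ is an annulus. Two meridian disks close this annulus up to a nonseparating sphere in $M$, which meets the core twice, with opposite signs. The dual class in $H^1(M;\mathbb Q)$ is thus nonzero and vanishes on the attaching circle. By Eliashberg's theorem \cite{El}, the sphere is null-homologous in $W_0$. So the class extends over $W_0$, and then over $W$. This contradicts $b_1(W)=0$.
\end{proof}

\begin{remark}
The same description shows that Corollary~\ref{cor:s3} needs some hypothesis. Let $\Gamma$ have a central $(-1)$-sphere meeting spheres of squares $-2$, $-3$ and $-7$, and let $v$ be the last of these. Then $M=S^3$. The resolution of $\Gamma_n$ is a negative definite filling, so it splits for large $n$, and hence $\xi=\xi_{\std}$.

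On the other hand, $X_n$ is the unit tangent bundle of the $(2,3,7+n)$ orbifold, with its connection form. It is therefore one boundary component of a connected Liouville domain with two boundary components \cite{Ge}. Capping the other component gives strong fillings of $X_n$ with arbitrarily large $b_2^+$, and those with $b_2^+\geq2$ cannot split.
\end{remark}

\end{document}
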